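\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}
\newcommand{\MT}{\mathrm{MT}}\newcommand{\Map}{\mathrm{Map}}\newcommand{\Pic}{\mathrm{Pic}}
\DeclareMathOperator*{\colim}{colim}\DeclareMathOperator*{\hocolim}{hocolim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\title{The topology of spaces of holomorphic maps to a projective surface}
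\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a connected smooth complex projective surface $S$ and a very ample divisor $H$ on it. For $\alpha\in\mathrm{NS}(S)$ and $\delta\geq1$, the \emph{Severi variety} $V_{\alpha,\delta}$ is the space of reduced curves of class $\alpha$ whose singularities, of arbitrary type, have $\delta$-invariants adding up to $\delta$. It carries the analytic topology of the Hilbert scheme. The normalisations of these curves form a bundle of Riemann surfaces $\pi\colon E\to V_{\alpha,\delta}$ with a map $f\colon E\to S$. Thus $V_{\alpha,\delta}$ parameterises holomorphic maps to $S$ which are birational onto their image. Writing $\MT$ for the Madsen--Tillmann spectrum $\mathrm{MTSO}(2)$, we show:

\begin{maintheorem}\label{thm:main}
Assume that $\alpha-K_S-20\delta H$ is ample. Then the Pontryagin--Thom map
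\[
V_{\alpha,\delta}\longrightarrow\Omega^\infty(\MT\wedge S_+)
\]
is an integral homology isomorphism onto a path component in degrees $*\leq\sqrt{8\delta}-16$. This range is optimal up to the additive constant: the conclusion fails, even rationally, in some degree less than $\sqrt{8\delta}$.
\end{maintheorem}

Under this assumption the curves are irreducible, of geometric genus $g=p_a(\alpha)-\delta$. The theorem then says that Segal's comparison between holomorphic and continuous maps holds for \emph{every} simply connected surface, provided that the source may vary in moduli.

\begin{maincorollary}\label{cor:segal}
If moreover $S$ is simply connected, the map
\[
V_{\alpha,\delta}\longrightarrow\Map_\alpha(\Sigma_g,S)/\!/\mathrm{Diff}^+(\Sigma_g)
\]
which forgets holomorphicity is an integral homology isomorphism in degrees $*\leq\sqrt{8\delta}-16$.
\end{maincorollary}

The surface may be of general type and need not contain any rational curve. Here are some consequences of Theorem~\ref{thm:main}, valid in its range of degrees.
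\begin{enumerate}
\item The analogue of Mumford's conjecture holds. If $e$ is the vertical Euler class of $\pi$, then $H^*(V_{\alpha,\delta};\bQ)$ is freely generated by those classes $\kappa(e^jc)=\pi_!(e^j\cdot f^*c)$ which have positive degree, where $j\geq0$ and $c$ runs through a homogeneous basis of $H^*(S;\bQ)$.
\item If $S$ is simply connected, then $H_1(V_{\alpha,\delta};\bZ)=0$ and $b_2(V_{\alpha,\delta})=b_2(S)+2$.
\item The map from $V_{\alpha,\delta}$ to the moduli stack $\mathcal M_g$ is split surjective on integral homology, by \cite{MW}.
\end{enumerate}

\subsection{Relations to previous work}

Segal \cite{Seg} compared holomorphic and continuous maps from a fixed Riemann surface to $\bP^m$. Our starting point is the extension of his theorem to higher dimensional sources by Aumonier \cite{Aum24}. Extensions to other projective targets rely on an abundance of rational curves, see e.g.\ \cite{DT} and the recent stable theorem for rationally connected varieties \cite{RC}. Ayala \cite{Aya} let the source vary when the target is $\bP^m$ and the degree exceeds $2g$, by combining Segal's theorem with those of Madsen--Weiss \cite{MW} and Cohen--Madsen \cite{CM}. That method needs every curve of genus $g$ to map to the target, which fails for the surfaces considered here. The proof of Theorem~\ref{thm:main} uses none of these three theorems.

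The stable homology of spaces of smooth hypersurfaces, which corresponds to $\delta=0$, is computed in \cite{Tom,Aum21,Aum23}. There the classes $\kappa(e^jc)$ satisfy many relations, and Theorem~\ref{thm:main} shows that all of them disappear as $\delta$ grows. Tautological divisor classes on Severi varieties of $\bP^2$ were studied by Diaz and Harris \cite{DH2}. Results of a similar spirit are known for branched covers of a disc \cite{Bia,DP} and for strata of differentials \cite{Tos}.

\subsection{Open questions}

Our hypothesis allows $\delta$ to grow linearly with the degree, whereas $p_a(\alpha)$ grows quadratically. We do not know whether $\delta$ can be a fixed proportion of $p_a(\alpha)$. Our argument is also purely homological, and does not determine the homotopy groups of $V_{\alpha,\delta}$.

\subsection{Proof strategy}

We first replace the equation of a curve by a continuous section of a jet bundle which is holomorphic only near the singular points. Vassiliev's method shows that the homology is unchanged in a range. These ``semi-holomorphic curves'' behave like configurations of $\delta$ nodes which are allowed to collide. An $m$-fold point absorbs $\binom m2$ nodes but has codimension $m-2$, and this accounts for the square root. We prove homological stability and a scanning theorem for them, adapting methods developed for configuration spaces and spaces of manifolds \cite{McD,GRW,RW13,KM}. The remaining input is local: the space of germs of plane curves, in which only $\delta$-constant deformations are allowed, is the infinite loop space $\Omega^{\infty-4}\MT$. Compare \cite{Szu} for classifying spaces of singular smooth maps. The Picard variety is handled as in \cite{Aum24}, where the idea is attributed to Tosteson.

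\subsection{Outline}

Section~\ref{sec:spaces} introduces the spaces we use, and Section~\ref{sec:germs} identifies the space of germs. Stability and scanning are the subjects of Sections~\ref{sec:stability} and~\ref{sec:scanning}. The comparison with algebraic curves, and the end of the proof, are in Section~\ref{sec:proof}.

\section{Spaces of curves and point-set topology}\label{sec:spaces}

\subsection{Conventions}

We describe a space $X$ by its families over compact polyhedra $K$. These form a sheaf, and the homotopy type of $X$ is that of the simplicial set $X(\Delta^\bullet)$. A subspace is \emph{open} if it is defined by a pointwise condition which is open in every family. A map is \emph{homology $r$-connected} if its relative homology vanishes in degrees $\leq r$. The next lemma is standard, see \cite{MS,ERW}.

\begin{lemma}\label{lem:cut}
Let $\{Y_a\}$ be an open cover of $Y$, and put $Y_T=\bigcap_{a\in T}Y_a$ for $T$ finite and non-empty. Then $\hocolim_TY_T\simeq Y$. Let $\rho\colon X\to Y$ be a map, with restriction $\rho_T$ over $Y_T$. If all inclusions $T\subset T'$ induce weak equivalences (resp.\ homology equivalences) from the homotopy fibres of $\rho_{T'}$ to those of $\rho_T$, then the same holds for the maps from the homotopy fibres of $\rho_T$ to those of $\rho$.
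\end{lemma}

We also need a variant of the microfibration lemma of Aumonier and Das used in \cite{Aum24}. A \emph{submersion} is a map which is locally a projection $B\times\bR^m\to B$.

\begin{lemma}\label{lem:sub}
Let $B$ be a locally compact semi-algebraic set and $p\colon X\to B$ a submersion.
\begin{enumerate}[label=(\roman*)]
\item Let $X'\to B$ be a submersion or a fibration. A map $X\to X'$ over $B$ which is homology $r$-connected on each fibre is homology $r$-connected. This remains true if $X$ is the realisation of a semi-simplicial space whose terms are disjoint unions of open subsets of $B$.
\item If $B$ is a vector space and the sheaves $R^{-i}p_!p^!\bZ$ are locally constant for $i\leq r$, then the inclusion of a fibre of $p$ is homology $r$-connected.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\mathcal K=Rp_!p^!\bZ$ is covariant in $X$, and its stalks compute the homology of the fibres. Verdier duality gives $C^*(X;M)\simeq R\mathrm{Hom}(\mathcal K,M)$ for each abelian group $M$. If a complex $\mathcal K'$ has homology sheaves only in degrees $>r$, then $R\mathrm{Hom}(\mathcal K',M)$ has cohomology only in degrees $>r$. Applying this to a cone gives (i), and applying it to a truncation gives (ii). When $X'$ is a fibration, first reduce to a trivial one by Lemma~\ref{lem:cut} and use a constant complex. In the semi-simplicial case use the total complex.
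\end{proof}

\subsection{Plane curve singularities}

Let $\{F=0\}$ have an isolated singularity at $0\in\bC^2$, with $\delta$-invariant $\delta_0$ and Milnor number $\mu\leq2\delta_0$. Let $\Phi_t=F+\sum t_jg_j$ be the unfolding defined by a basis $g_1,\dots,g_\mu$ of the Milnor algebra. We use the following classical facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The total $\delta$-invariant of $\{\Phi_t=0\}$ in a small ball is upper semicontinuous. The locus $B$ where it equals $\delta_0$ is analytic of codimension $\delta_0$, and its general member is nodal. The normalisation $\widetilde B$ is smooth and maps homeomorphically to $B$. Over $\widetilde B$ the curves admit a simultaneous normalisation. See \cite{DH1} and \cite[Chapter~II.2]{GLS}.
\item\label{S2} The locus in $\widetilde B$ with given topological types of singularities has complex codimension equal to the sum, over these singularities, of the numbers
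\[
c=\sum_q m_q-\#\{q\text{ free}\}-1.
\]
Here $q$ runs through the essential infinitely near points, $m_q$ is the multiplicity, and the singular point itself counts as free. See \cite[Sections~2--3]{KP}.
\item\label{S3} The Jacobian ideal contains $\mathfrak m^\mu$. The singularities defined by $F$ and $F+G$ are isomorphic if $G\in\mathfrak m^{\mu+2}$ (finite determinacy) or if $G\in(F,\partial_xF,\partial_yF)^3$ (Tougeron's theorem).
\end{enumerate}
A singularity has $\delta$-invariant $\sum\binom{m_q}2$, and $\sum(m_q-1)\leq c+1$, so this is at most $\binom{c+2}2$. The latter function is superadditive for $c\geq1$, and $c=0$ only for a node. Hence:
\begin{equation}\label{eq:codim}
\text{on a stratum of codimension $c$, the non-nodal points have total $\delta$-invariant at most }\tbinom{c+2}2 .
\end{equation}

\begin{lemma}\label{lem:versal}
Let $F_k$ be a continuous family of holomorphic functions with $F_{k_0}=F$. For $k$ near $k_0$ we have $F_k=\Phi_{t(k)}\circ\varphi_k$ on a fixed neighbourhood of $0$, where $t(k)$ and the coordinate changes $\varphi_k$ depend continuously on $k$.
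\end{lemma}
\begin{proof}
Let $\mathcal B$ be the Banach algebra of a small polydisc which is privileged for the Jacobian ideal \cite{Dou}. Then $(v,a)\mapsto v(F)+\sum a_jg_j$ is a split surjection $\mathcal B^2\oplus\bC^\mu\to\mathcal B$. This persists when $F$ is replaced by $\Phi_t+s(F_k-F)$ with $s\in[0,1]$, $t$ small and $k$ near $k_0$. Let $(v,a)$ be the resulting small preimage of $F_k-F$. The vector field $\partial_s-v-\sum a_j\partial_{t_j}$ annihilates $\Phi_t+s(F_k-F)$. Integrate it from $(s,t)=(1,0)$ to $s=0$.
\end{proof}

Call a continuous family of reduced curves \emph{$\delta$-constant} if, for each singular point of each member, the nearby members have the same total $\delta$-invariant in a small ball around that point. By \ref{S1} and Lemma~\ref{lem:versal}, the normalisations then form a continuous family of Riemann surfaces. Conversely, a continuous family of birational parameterisations is $\delta$-constant. Indeed, twice the total $\delta$-invariant is the number of zeros of $\partial_yF$ minus that of $dx$ on the normalisation, and the argument principle applies.

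\subsection{Semi-holomorphic curves}

Fix a holomorphic line bundle $L$ on $S$. Its bundle of $1$-jets $J$ has complex rank $3$, and the zeros of $j^1F$ are the singular points of $\{F=0\}$.

\begin{definition}
A \emph{semi-holomorphic curve} is a continuous section $\psi$ of $J$ which, near each of its zeros, equals $j^1F$ for a holomorphic $F$ defining an isolated singularity. In a family we ask that, near each zero $(k_0,z)\in K\times S$, we have $\psi_k=j^1F_k$ for a continuous $\delta$-constant family $F_k$.
\end{definition}

For a compact set $A\subset S$, let $\Psi(A)$ be the space of germs along $A$ of semi-holomorphic curves. Its families are germs along $K\times A$. Define in the same way the space $\cC(A)$ of germs of reduced holomorphic curves, and the space $\cH(A)$ of germs of holomorphic sections of $L$ with reduced zero locus. In both cases we allow only $\delta$-constant families. There are natural maps
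\[
\cC(A)\longleftarrow\cH(A)\xrightarrow{\ j^1\ }\Psi(A).
\]
A \emph{boundary condition} $b$ is a nowhere vanishing section of $J$ along a hypersurface bounding $A$. We write $\Psi(A;b)$ for the space of curves which stop at that hypersurface with value $b$. A subscript $\delta$ fixes the total $\delta$-invariant. Curves with matching boundary conditions can be glued. Restriction to boundary conditions is a Serre fibration, as homotopies can be extended over a thin collar without zeros.

Diffeomorphisms do not act on $\Psi$, but the following lemma serves instead.

\begin{lemma}\label{lem:move}
Let $Z\subset K\times S$ be compact, with fibres $Z_k$ of at most $n$ points, and let $v$ be a smooth vector field on $S$. On a bounded time interval, the flow of $v$ can be $C^0$-approximated by a family of isotopies $h_{k,t}$, covered by linear isomorphisms of $J$, which near $Z$ are induced by holomorphic isomorphisms of $(S,L)$. They can be taken stationary outside any given neighbourhood of the support of $v$.
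\end{lemma}
\begin{proof}
Given at most $n$ points, $v$ has a $C^0$-approximation which is holomorphic near them. Lift it to a linear vector field on $J$ which near these points is induced by a holomorphic lift to $L$. As $S^n$ is compact, there are $\eta>0$ and finitely many such fields $v_a$ such that, for any $n$ points, some $v_a$ is holomorphic on their $2\eta$-neighbourhood. Divide time into steps during which points move by less than $\eta$. In each step, flow along $\sum\lambda_a(k)v_a$. Here $\lambda$ is a partition of unity on $K$ such that $\lambda_a(k)\neq0$ only if $v_a$ is holomorphic near the closed $\eta$-neighbourhood of the current position of $Z_k$. Gr\"onwall's inequality gives the approximation.
\end{proof}

Taking for $Z$ the zero set, we may thus push families of semi-holomorphic curves along any flow, up to an arbitrarily small error.

\begin{lemma}\label{lem:isotopy}
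Let $Q\times[0,1]\subset S$ be an embedded cylinder on a compact $3$-manifold $Q$.
\begin{enumerate}[label=(\roman*)]
\item If $x$ is interior to a closed ball $D$, then $\Psi(D)\to\Psi(x)$ is a weak equivalence.
\item If $b$ is a boundary condition on $Q\times0$, then $\Psi(Q\times[0,1];b)$ is contractible.
\item Gluing on the cylinder as a collar, with a fixed nowhere vanishing section, is a weak equivalence between spaces with the corresponding boundary conditions.
\item If each component of $Q$ has boundary, (iii) holds for any semi-holomorphic curve on the cylinder with no zeros on its two ends.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), push along a flow which expands small neighbourhoods of $x$ over $D$. For (ii), push the zeros out through $Q\times1$; the nowhere vanishing sections extending $b$ form a contractible space. For (iii), pushing the zeros out of the collar shows that the target is equivalent to its subspace with no zeros on the collar, and this is equivalent to the source. For (iv), move the zeros of the given curve out through $\partial Q\times(0,1)$ and apply (iii).
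\end{proof}

From now on $N$ denotes the complement in $S$ of a non-empty finite collection of open balls with disjoint closures, and $b$ is a boundary condition on $\partial N$. Corners are rounded when needed. Put $q(i)=\binom{\lfloor i/2\rfloor+2}2$.

\begin{lemma}\label{lem:generic}
The inclusion into $\Psi_\delta(N;b)$ of the open subspace of curves with at least $\delta-q(i)$ nodes is $i$-connected.
\end{lemma}
\begin{proof}
Take a family over a disc $K$ of dimension at most $i$, whose closed set of bad parameters misses $\partial K$. Near any parameter, Lemma~\ref{lem:versal} gives a map $t$ to a product of manifolds $\widetilde B$. On any open subset $O$ of such a chart, perturb $t$ off the strata of real codimension greater than $i$, by an amount tending to zero at the frontier of $O$. Replace $F_k$ accordingly near the zeros, and interpolate with $\psi_k$ across shells on which $\psi_k\neq0$. By \eqref{eq:codim}, no bad parameter is left in $O$.

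Now suppose that the bad set lies in a $j$-dimensional subpolyhedron disjoint from $\partial K$. Triangulate finely and apply this procedure to the open barycentric stars of the barycentres of its $j$-simplices, which are disjoint. The bad set then lies in the $(j-1)$-skeleton, and we conclude by descending induction.
\end{proof}

\section{The space of germs of curves}\label{sec:germs}

Let $E\to K$ be a family of oriented surfaces and $f\colon E\to M$ a map to a manifold. If $A\subset M$ is closed and $f^{-1}(A)$ is compact, the Pontryagin--Thom construction gives a map
\[
K\longrightarrow\Omega^\infty\big(\MT\wedge M/(M-A)\big),
\]
where the quotient is a homotopy cofibre. It depends on a contractible space of choices and is compatible with shrinking $A$. We apply it to normalisations.

\begin{theorem}\label{thm:germs}
For $0\in\bC^2$, the map $\cC(0)\to\Omega^\infty(\MT\wedge S^4)$ is a weak equivalence.
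\end{theorem}
\begin{proof}
Define a space $\cE_n$ as follows. A family over $K$ consists of a family of Riemann surfaces $E\to K$, a fibrewise holomorphic and nowhere locally constant map $f\colon E\to\bC^2$, and a fibrewise smooth map $h\colon E\to\bR^n$, such that $W=\{f=0,\,h=0\}$ is compact. We retain only the germ along $W$. To dispose of isomorphisms we embed $E$ fibrewise in $\bR^\infty$. Adding a small constant to $f$ shows that $\cE_n$ is connected.

\emph{Step 1: $\cC(0)\simeq\cE_0$.} Normalisation identifies $\cC(0)$ with the open subspace where $f$ is birational onto its image. Locally on $K$, choose linear coordinates such that $x\circ f$ is a branched cover of a disc, unbranched over points $x_1,\dots,x_l$. By adding holomorphic functions to $y\circ f$, we can freely perturb its values above these points. If $f$ is not birational then two values coincide above each $x_j$, which is a condition of complex codimension $l$. Take $2l>\dim K$ and argue as in Lemma~\ref{lem:generic}.

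\emph{Step 2: $\cE_n\simeq\Omega\cE_{n+1}$.} For an interval $I$, define $\cE_nI$ by adding a function $u\colon E\to\bR$ to the data and using $W=\{f=0,\,h=0,\,u\in I\}$. Rescaling $u$ shows that $\cE_n[0,1]\simeq\cE_{n+1}$. Translating $u$ shows that $\cE_n[0,\infty)$ and $\cE_n(a,1]$ are contractible. Forgetting $u$ shows that $\cE_n(a,\infty)\simeq\cE_n$.

Consider the restriction $\rho\colon\cE_n[0,\infty)\to\cE_n[0,1]$. Since $f$ is holomorphic, $W$ has \emph{finite} fibres over $K$. The open subspaces $Y_a=\{a\notin u(W)\}$, for $0<a<1$, therefore cover the target. Over $Y_T$, with $a=\max T$, a germ is the disjoint union of its parts with $u<a$ and $u>a$. So $\rho_T$ is the product of an identity map with $\cE_n(a,\infty)\to\cE_n(a,1]$, and has homotopy fibre $\cE_n$. Changing $T$ acts on this fibre by disjoint union with a fixed germ, which is an equivalence as $\cE_n$ is connected. Lemma~\ref{lem:cut} gives a fibre sequence
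\[
\cE_n\longrightarrow\cE_n[0,\infty)\longrightarrow\cE_n[0,1].
\]
The Pontryagin--Thom construction maps it to the path fibration of $\Omega^\infty(\MT\wedge S^{n+5})$.

\emph{Step 3: large $n$.} In a family of dimension at most $2n-5$, a generic $h$ has at most one zero in each fibre and is an immersion there. So in degrees $\leq2n-6$ the homotopy groups of $\cE_n$ are those of the open subspace where each fibre of $W$ has at most one point, at which $h$ is an immersion. In this subspace, the fibres of $E$ near $W$ are discs embedded in $\bR^n$, each with a point $p$ closest to the origin. Record
\[
(T_p,\,h(p),\,f(p))\in\gamma^\perp\oplus\bC^2,
\]
where $\gamma$ is the tautological bundle on $\mathrm{Gr}_2^+(\bR^n)$. The remaining data are a germ of surface with given tangent plane, a complex structure on it, and the non-zero holomorphic germ $f-f(p)$. Each is a contractible choice. Our subspace is therefore equivalent to the Thom space $S^4\wedge\mathrm{Th}(\gamma^\perp)$, and the Pontryagin--Thom map becomes the canonical map to $\Omega^\infty(\MT\wedge S^{n+4})$. This is an isomorphism on homotopy groups in degrees $\leq2n-6$, by Freudenthal's theorem and the connectivity of $\mathrm{Gr}_2^+(\bR^n)\to B\mathrm{SO}(2)$. By Step 2 we have $\pi_i\cE_0=\pi_{i+n}\cE_n$, and it suffices to take $n\geq i+6$.
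\end{proof}

\begin{lemma}\label{lem:stalk}
For $x\in S$, the map $\cH(x)\to\Psi(x)$ is a weak equivalence, and $\cH(x)$ is the homotopy fibre of the map $\cC(x)\to B\bC^\times$ given by $C\mapsto\cO(C)|_x$. In particular $\Psi(x)$ is simply connected.
\end{lemma}
\begin{proof}
Let $\psi_k$ be a family of germs. For $k$ near the closed set $\{\psi_k(x)=0\}$ we have $\psi_k=j^1F_k$. Using a cutoff function on $K$, interpolate between $F_k$ and the affine function with $1$-jet $\psi_k(x)$. This gives a family $F'_k$ in $\cH(x)$. The linear homotopy from $\psi_k$ to $j^1F'_k$ fixes the value at $x$, is constant near the zeros, and preserves holomorphicity. This proves the first claim.

An equation for $C$ is a germ of isomorphism $\cO(C)\cong L$, and the germs with a given value at $x$ form a convex set. This proves the second claim. By Theorem~\ref{thm:germs}, $\cC(x)$ is simply connected and $\pi_2\cC(x)=\bZ$ is generated by a family of parallel lines. The bundle $\cO(C)|_x$ has degree $\pm1$ on this family, whence the last claim.
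\end{proof}

\section{Homological stability}\label{sec:stability}

A \emph{stabilisation} is a map $\Psi_{\delta-1}(N;b)\to\Psi_\delta(N';b')$ which glues to a boundary sphere of $N$ a collar whose only zero is a node. The space of germs of nodes is connected, and $J-0$ has $4$-connected fibres. Any two such collars with the same boundary conditions are therefore homotopic. Hence all stabilisations at a given sphere agree up to the equivalences of Lemma~\ref{lem:isotopy}(iii). In particular, on homology, two with the same source have the same kernel, and two with the same target have the same image.

\begin{theorem}\label{thm:stability}
Stabilisations are homology $i$-connected when $\delta\geq s(i)=q(i)+3i+3$.
\end{theorem}

Write $X=\Psi_\delta(N;b)$ and $m=2i+1$. Choose disjoint half-balls $D_0,\dots,D_m\subset N$ along one boundary sphere. On each $D_j$ fix a curve $\theta_j$ extending $b$, whose only zero is an interior node. Let $X^I\subset X$ be the subspace of curves equal to $\theta_j$ on $D_j$ for all $j\in I$. It is of the form $\Psi_{\delta-|I|}(N';b')$, and dropping one index is a stabilisation. We have to show that $H_i(X,X^0)=0$.

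\begin{lemma}\label{lem:tether}
If $\delta\geq q(i)+2i+2$, every class in $H_i(X,X^0)$ comes from the complex
\[
\sum_{j\geq1}C_*(X^j)\Big/\sum_{j\geq1}C_*(X^{0j}).
\]
\end{lemma}
\begin{proof}
Represent the class by a family $\psi\colon(K,K')\to(X,X^0)$. By Lemma~\ref{lem:generic}, applied to $X$ and $X^0$, we may assume that each $\psi_k$ has at least $2i+2$ nodes. By Lemma~\ref{lem:move} we may assume that there are no zeros in $D_1,\dots,D_m$.

A \emph{tether} consists of a contractible subpolyhedron $O\subset K$, an index $j\geq1$, and a continuous family over $O$ of smooth embedded arcs $\gamma_k$ in the interior of $N$, from $\partial D_j$ to a node of $\psi_k$. The arcs must otherwise avoid the zeros and $D_1,\dots,D_m$, and also $D_0$ when $k\in K'$. Given a tether, there is a deformation of $\psi|_O$ into $X^j$ supported arbitrarily close to $D_j\cup\gamma_k$. To construct it, move the node along the arc, deform its germ to that of $\theta_j$, and then deform the rest of $\psi|_{D_j}$ to $\theta_j$. There are no obstructions, since $O$ is contractible and $S^5$ is $4$-connected.

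For $k\in K$ form a graph whose vertices are the tethers with $k$ interior to $O$. Two are adjacent if their indices differ and their arcs at $k$ are disjoint. Any $2i$ vertices have a common neighbour, because an index and a node remain available and generic arcs in a $4$-manifold are disjoint. The clique complex of such a graph is $(i-1)$-connected \cite[Theorem~3.1]{Kah}. (The proof, an induction applying the nerve theorem to the cover by stars, is valid for infinite graphs.) Adjacency is an open condition on $k$. So the clique complexes are the fibres of the realisation $\widetilde K\to K$ of a semi-simplicial space of open subsets of $K$. By Lemma~\ref{lem:sub}(i), this map and its restriction $\widetilde K'\to K'$ are homology $i$-connected. Our class thus lifts to $H_i(\widetilde K,\widetilde K')$.

A cycle representing the lift involves finitely many cliques, each over a compact set. Choose the deformations so thin that those in each clique have disjoint supports there, and that they miss $D_0$ over $K'$. At a point with barycentric coordinates $(t_v)$, run the deformation of the tether $v$ for time $\min(1,2mt_v)$. A clique has at most $m$ vertices, so the open sets $\{t_v>1/2m\}$ cover the cycle. Each of them now maps into some $X^j$, and we conclude by subdividing.
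\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
We argue by induction on $i$, for all $(N;b)$ at once. The complex in Lemma~\ref{lem:tether} has a Mayer--Vietoris spectral sequence with
\[
E^1_{p,i-p}=\bigoplus_{|I|=p+1}H_{i-p}(X^I,X^{I\cup0}).
\]
If $\delta\geq s(i)-1$ and $p\geq1$, then $\delta-p-1\geq s(i-p)$ and this group vanishes by induction. So
\[
\bigoplus_jH_i(X^j,X^{0j})\longrightarrow H_i(X,X^0)
\]
is onto whenever $\delta\geq s(i)-1$. If $\delta\geq s(i)$, we can apply this again to each $X^j$, with new half-balls. Hence $H_i(X,X^0)$ is generated by the images of classes $z\in H_i(X^{jl},X^{0jl})$.

The boundary $\partial z$ is killed by the stabilisation $X^{0jl}\to X^{jl}$, and therefore by the stabilisation $X^{0jl}\to X^{0j}$. So the image of $z$ in $H_i(X^j,X^{0j})$ comes from $H_i(X^j)$. But $H_i(X^j)$ and $H_i(X^0)$ have the same image in $H_i(X)$. Thus $z$ maps to zero in $H_i(X,X^0)$.
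\end{proof}

For the rest of the paper we put $r=\lfloor\sqrt{8\delta}\rfloor-15$. Since $8s(i)\leq i^2+30i+32\leq(i+15)^2$, we have $s(r)\leq\delta$ if $r\geq0$. Until \S\ref{subsec:sharp} we assume $r\geq1$, as the range in Theorem~\ref{thm:main} is otherwise empty.

\section{Scanning}\label{sec:scanning}

Following Gromov \cite[\S2.2.1]{Gro}, let $\Psi^\#(A)$ be the space of families $(\psi_x)_{x\in A}$ in which $\psi_x$ is a germ at $x$. Translations in charts show that this is the space of sections of a locally trivial bundle with fibre $\Psi(x)$. In particular, $\Psi^\#$ takes unions of polyhedra to homotopy pullbacks. We write $\Psi^\#(A;b)$ for the homotopy fibre of the restriction to the hypersurface, and define $\cH^\#$ and $\cC^\#$ similarly. Taking germs gives the \emph{scanning map} $\Psi\to\Psi^\#$.

\begin{theorem}\label{thm:scan}
The scanning map $\Psi_\delta(S)\to\Psi^\#(S)$ is homology $r$-connected onto a path component.
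\end{theorem}

We first treat two cases in which there is a boundary.

\begin{lemma}\label{lem:handles}
Let $A\subset S$ be built from handles of index at most $3$, starting either from the empty set or from a collar with a boundary condition on its other end. Then scanning is a weak equivalence for $A$.
\end{lemma}
\begin{proof}
Balls and collars are covered by Lemma~\ref{lem:isotopy}(i) and (ii). We induct on the largest index, and then on the number of handles. Write $A=A'\cup D$, where $D$ is a handle of index $1\leq j\leq3$ and $A'\cap D=Q\times[0,1]$ with $Q=S^{j-1}\times D^{4-j}$. Orient the interval towards the centre of $D$.

Cover $\Psi(A')$ by the open subspaces $Y_a$, for $0<a<1$, of curves with no zero on $Q\times a$. Let $\rho\colon\Psi(A)\to\Psi(A')$ be the restriction and let $a=\max T$. Both $\rho^{-1}Y_T$ and $Y_T$ fibre over the space of curves on the part up to level $a$ with no zeros on the levels in $T$. The fibres are respectively $\Psi(D_{\geq a};b)$, where $D_{\geq a}$ is the part beyond level $a$, and the contractible space $\Psi(Q\times[a,1];b)$. So the homotopy fibre of $\rho_T$ is $\Psi(D_{\geq a};b)$. Changing $T$ acts by gluing a cylinder, which is an equivalence by Lemma~\ref{lem:isotopy}(iv).

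By Lemma~\ref{lem:cut}, $\rho$ has homotopy fibres $\Psi(D_{\geq a};b)$. The same argument applies to $\Psi(D)\to\Psi(A'\cap D)$, so $\Psi$ takes $A'\cup D$ to a homotopy pullback. As $A'\cap D$ is built from handles of index less than $j$, the induction goes through.
\end{proof}

\begin{lemma}\label{lem:punctured}
If $N$ has at least two boundary spheres, then $\Psi_\delta(N;b)\to\Psi^\#(N;b)$ is homology $r$-connected onto a path component.
\end{lemma}
\begin{proof}
Let $\partial_0$ be one boundary sphere and $\partial_1$ the union of the others. Stabilise repeatedly at $\partial_0$ to obtain $N=N_0\subset N_1\subset\cdots$, with boundary conditions $b_n$ on the moving sphere only. Consider the restriction to a collar of $\partial_1$,
\[
\rho\colon\colim_n\Psi(N_n;b_n)\longrightarrow\Psi(\partial_1\times[0,1]).
\]
By Lemma~\ref{lem:handles} it is equivalent to the corresponding map for $\Psi^\#$. The maps in that colimit are equivalences, so the homotopy fibre of $\rho$ is $\Psi^\#(N;b)$.

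Now cut along the levels of the collar, as in the previous proof. The homotopy fibre of $\rho_T$ has the form
\[
\colim_n\Psi(N_n;b_n\sqcup b|_{\partial_1})=\coprod_{d\in\bZ}\colim_n\Psi_{d+n}(N_n;b_n\sqcup b|_{\partial_1}).
\]
Changing $T$ glues a collar to $\partial_1$. By \ref{S1} and Lemma~\ref{lem:move}, this collar can be deformed to have only nodes, at distinct levels. The gluing is then a composite of stabilisations, and so a homology equivalence of the colimits by Theorem~\ref{thm:stability}. By Lemma~\ref{lem:cut}, scanning is a homology equivalence from the displayed space to $\Psi^\#(N;b)$. Finally, the map from $\Psi_\delta(N;b)$ to the term $d=\delta$ is homology $r$-connected by Theorem~\ref{thm:stability}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scan}]
Choose pairwise disjoint sets $Q_1,Q_2,\ldots\subset S$, each a union of two disjoint closed balls. Cover $\Psi_\delta(S)$ by the open subspaces $Y_a$ of curves with no zero in $Q_a$. Then $Y_T$ fibres over
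\[
B_T=\prod_{a\in T}\Psi_0(Q_a)\simeq(S^5)^{2|T|},
\]
with fibre a space $\Psi_\delta(N;b)$ as in Lemma~\ref{lem:punctured}. In particular $\Psi_\delta(S)$ is connected, and maps to a single component $\Gamma$ of $\Psi^\#(S)$.

Let $\Gamma_T$ be the homotopy pullback of $\Gamma\to\prod_{a\in T}\Psi^\#(Q_a)\leftarrow B_T$. It is connected by Lemma~\ref{lem:stalk}. As $B_T$ is simply connected, its fibre over $B_T$ is a single component of $\Psi^\#(N;b)$. By Lemma~\ref{lem:punctured} and the Serre spectral sequence, $Y_T\to\Gamma_T$ is homology $r$-connected. The same then holds for $\Psi_\delta(S)\simeq\hocolim_TY_T\to\hocolim_T\Gamma_T$. The homotopy fibre of $\hocolim_T\Gamma_T\to\Gamma$ is the join of the homotopy fibres of all the maps $\Psi_0(Q_a)\to\Psi^\#(Q_a)$. An infinite join of non-empty spaces is contractible, which finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

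We now assume that $\alpha-K_S-20\delta H$ is ample and that $c_1(L)=\alpha$. By Kodaira vanishing, $L$ has no higher cohomology, and $L-(20\delta-2)H$ is $0$-regular, hence globally generated. Therefore the sections of $L$ restrict surjectively to any subscheme of length less than $20\delta$, and those of $L-4\delta H$ to any subscheme of length less than $16\delta$.

\subsection{Algebraic and semi-holomorphic curves}

Let $\widehat V_L\subset H^0(L)$ be the space of equations of the curves in $V_{\alpha,\delta}\cap|L|$.

\begin{theorem}\label{thm:approx}
The map $j^1\colon\widehat V_L\to\Psi_\delta(S)$ is homology $r$-connected.
\end{theorem}

We need a form of Vassiliev's resolution \cite{Vas}, truncated as in \cite{Mos,Aum21}.

\begin{lemma}\label{lem:vassiliev}
Let $M\subset S$ be the complement of a finite set, and let $\cG$ and $W$ be finite dimensional real vector spaces. Let $(G,w)\mapsto\sigma_{G,w}$ be an affine map to the continuous semi-algebraic sections of $J|_M$. Assume that $\{\sigma_{G,w}(x)=0\}$ is proper over $\cG\times W$, and that varying $G$ prescribes arbitrary values at any $r+1$ distinct points. Let $P\subset\cG\times W$ be the set of nowhere vanishing sections. Then $P\cap\{w=0\}\to P$ is homology $r$-connected.
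\end{lemma}
\begin{proof}
Let $\Sigma$ be the complement of $P$ and $m=\dim\cG$. Let $\Sigma'$ be the space of points of $\Sigma$ together with a formal convex combination of at most $r$ zeros. Filter it by the number of zeros used. Each stratum is an affine bundle over the product of $W$ with a bundle of open simplices over a configuration space, and so is trivial over $W$. The groups $H^i_c(\Sigma'_w)$ therefore form locally constant sheaves on $W$.

The proper surjection $\Sigma'_w\to\Sigma_w$ has contractible fibres, except over sections with more than $r$ zeros. The preimage of these is semi-algebraic. Marking $r+1$ zeros shows that its dimension is at most
\[
m+(4-6)(r+1)+(r-1)=m-r-3.
\]
By the Leray spectral sequence, $H^i_c(\Sigma_w)\cong H^i_c(\Sigma'_w)$ for $i\geq m-r-1$. The long exact sequence of $\Sigma\subset\cG\times W$ now shows that the sheaves with stalks $H_c^{m-i}(P_w)=H_i(P_w)$ are locally constant for $i\leq r$. Apply Lemma~\ref{lem:sub}(ii).
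\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $\cY\subset H^0(L)\times\mathrm{Sym}^\delta S$ consist of the pairs $(F,\xi=\sum\delta_zz)$ such that each $z$ in the support $|\xi|$ is an isolated singularity of $\{F=0\}$ with $\delta$-invariant $\delta_z$. Other singularities are allowed. By semicontinuity, $\cY$ is locally compact, and the other singularities stay away from $|\xi|$ locally uniformly on $\cY$. Let $P$ be the space of triples $(F,\xi,\tau)$, where $\tau$ is a continuous section of $J$ vanishing near $|\xi|$ (locally uniformly in families) and $j^1F+\tau$ has no zero outside $|\xi|$. Our map factors as $\widehat V_L\to P\to\Psi_\delta(S)$.

\emph{Step 1: $P\to\Psi_\delta(S)$ is a weak equivalence.} The families in $P$ are exactly the families in $\Psi_\delta(S)$ whose local equations $F_k$ extend to global sections. Given any family $\psi$, we claim that there is a continuous family $F'_k\in H^0(L)$ such that, near the zeros,
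\begin{equation}\label{eq:close}
F'_k-F_k\in(F_k,\partial_xF_k,\partial_yF_k)^3\quad\text{and}\quad|j^1F'_k-\psi_k|\leq C|\psi_k|^2 .
\end{equation}
These conditions are convex, so we may work near a parameter $k_0$. At the zeros of $\psi_{k_0}$, the ideals $((\partial_xF_{k_0})^3,(\partial_yF_{k_0})^3)$ have total colength $9\sum\mu_z\leq18\delta$. On privileged polydiscs around these zeros, the operator
\[
(F',a_1,a_2)\longmapsto F'+a_1(\partial_xF_k)^3+a_2(\partial_yF_k)^3,\qquad F'\in H^0(L),
\]
is therefore split surjective for $k=k_0$, hence for nearby $k$. Applying a continuous right inverse to $F_k$ proves the claim.

Let $\chi$ be a cutoff function equal to $1$ near the zeros and supported where \eqref{eq:close} holds and $C|\psi|<1$. The homotopy $\psi+t\chi(j^1F'-\psi)$ does not change the zero set, and by \ref{S3} it does not change the singularities. It ends in $P$ and preserves families in $P$, as required.

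\emph{Step 2: $\widehat V_L\to P$ is homology $r$-connected.} Let $U_1\subset U_2\subset\cdots$ be finite dimensional spaces of continuous semi-algebraic sections of $J$ with dense union, and put $W_n=U_1\oplus\cdots\oplus U_n$. Using a semi-algebraic metric, associate to $w\in W_n$ the section
\[
\tau_w=\sum_j\max\big(0,\mathrm{dist}(-,|\xi|)-1/j\big)\,w_j .
\]
Let $P_n\subset\cY\times W_n$ be the open set where $(F,\xi,\tau_w)\in P$. Then $P_0=\widehat V_L$. Uniform approximation and linear homotopies show that $\colim P_n\to P$ is a weak equivalence. It suffices to treat $P_0\to P_n$.

Embed $S$ in $\bP^l$ by $H$. For a linear form $\lambda$ and $z\in S$, let $\lambda_z$ be the orthogonal projection of $\lambda$ to the forms vanishing at $z$. Fix more than $l\delta$ forms $\lambda$ in general linear position. The sections $\prod_z\lambda_z^{4\delta_z}$ of $4\delta H$ depend continuously on $\xi$. Their common zero set is $|\xi|$, since for $x\neq z$ at most $l$ of the forms satisfy $\lambda_z(x)=0$. Put
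\[
\cG=\bigoplus_\lambda H^0(L-4\delta H),\qquad G_\xi=\sum_\lambda G_\lambda\prod_z\lambda_z^{4\delta_z}\quad\text{for }G\in\cG .
\]
The section $G_\xi$ vanishes at $z$ to order at least $4\delta_z\geq\mu_z+2$. By \ref{S3}, the map $(F,\xi,G)\mapsto(F+G_\xi,\xi,G)$ is a self-homeomorphism of $\cY\times\cG$. It identifies $P_n\times\cG$ with the open subset of $\cY\times\cG\times W_n$ where $j^1(F+G_\xi)+\tau_w$ has no zero outside $|\xi|$.

Project this subset to $\cY$. Each fibre satisfies the hypotheses of Lemma~\ref{lem:vassiliev} with $M=S-|\xi|$. Properness holds because $|j^1G_\xi|=o(|j^1F|)$ near $|\xi|$, by \ref{S3}. Values can be prescribed at $r+1$ points because $3(r+1)<16\delta$. Lemma~\ref{lem:sub}(i) now shows that $P_0\times\cG\to P_n\times\cG$ is homology $r$-connected.
\end{proof}

\subsection{Varying the line bundle}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:main}]
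By Theorem~\ref{thm:germs}, $\cC^\#(S)$ is equivalent to the space of sections of the bundle with fibres $\Omega^\infty(\MT\wedge S/(S-x))$. Poincar\'e duality identifies this with $\Omega^\infty(\MT\wedge S_+)$, through the collapse maps $S_+\to S/(S-x)$. By naturality, the map in the theorem becomes the scanning map $V_{\alpha,\delta}\to\cC^\#(S)$.

The lines $\cO(C)|_x$ define a map $\cC^\#(S)\to\Map(S,B\bC^\times)$. A Poincar\'e bundle $\mathcal P$ gives an equivalence $\Pic^\alpha(S)\times B\bC^\times\simeq\Map_\alpha(S,B\bC^\times)$. Let $\widehat V$ and $\widehat\Gamma$ be the homotopy fibres over $B\bC^\times$ of $V_{\alpha,\delta}$ and of the part of $\cC^\#(S)$ of class $\alpha$. The universal curve has line bundle $\mathcal P\otimes\cO(1)$, so $\widehat V$ is the space of pairs $(L,F)$ with $L\in\Pic^\alpha(S)$ and $F\in\widehat V_L$.

The projection $\widehat V\to\Pic^\alpha(S)$ is a submersion. Indeed, inside the vector bundle with fibres $H^0(L)$, the space $\widehat V$ is locally the preimage of a product of strata $B$ under a holomorphic map to the bases of the unfoldings. This map is submersive on each fibre, because $H^0(L)$ surjects onto the sum of the Milnor algebras, and the strata $B$ are topological manifolds by \ref{S1}.

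By Lemma~\ref{lem:stalk}, the homotopy fibre of $\widehat\Gamma\to\Pic^\alpha(S)$ at $L$ is $\cH^\#(S)\simeq\Psi^\#(S)$. By Theorems~\ref{thm:approx} and~\ref{thm:scan}, the map from $\widehat V_L$ to this fibre is homology $r$-connected onto a component. That component varies continuously with $L$, since a submersion has local sections. Lemma~\ref{lem:sub}(i) shows that $\widehat V\to\widehat\Gamma$ is homology $r$-connected onto a component. The Serre spectral sequence over $B\bC^\times$ gives the same for $V_{\alpha,\delta}\to\cC^\#(S)$. In particular it is an isomorphism in degrees $*\leq r-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:segal}]
Let $F\in\widehat V_L$ have singular cycle $\xi$. The set of $G\in\cG$ with $F+G_\xi\in\widehat V_L$ has a complement of real codimension at least $2$, so it is connected. Its general member defines an irreducible curve by Bertini's theorem. The normalisations form a bundle over this set, so $\{F=0\}$ is irreducible and the map in the corollary is defined.

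For simply connected $S$, the Pontryagin--Thom map from $\Map_\alpha(\Sigma_g,S)/\!/\mathrm{Diff}^+(\Sigma_g)$ to a component of $\Omega^\infty(\MT\wedge S_+)$ is an integral homology isomorphism when $2{*}+4\leq g$. This is due to Cohen and Madsen \cite{CM}, and to Randal-Williams \cite{RW16} in the case of closed surfaces. Since $K_S+3H$ is nef, we have $\alpha\cdot(\alpha+K_S)\geq(20\delta-3)(20\delta-6)$, and so $g\geq100\delta^2$. This range therefore contains ours.
\end{proof}

\subsection{Optimality of the range}\label{subsec:sharp}

\begin{proposition}\label{prop:sharp}
If $\binom k2>\delta$, then the class $\kappa(e^{k-1})\in H^{2k-4}(V_{\alpha,\delta};\bQ)$ is a polynomial in the classes $\kappa(e^jc)$ with $j<k-1$.
\end{proposition}

No such relation holds on a component of $\Omega^\infty(\MT\wedge S_+)$. The least admissible $k$ satisfies $k\geq3$ and $(k-2)^2<2\delta$, so $0<2k-4<\sqrt{8\delta}$. The proposition thus completes the proof of Theorem~\ref{thm:main}.

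\begin{proof}
Consider $\delta$-constant families of germs of curves along the zero section of a rank $2$ complex vector bundle $T\to K$, with normalisation $f\colon E\to T$. By Theorem~\ref{thm:germs} and the Leray--Hirsch theorem, their ring of rational characteristic classes is
\[
\bQ[c_1(T),c_2(T),s_0,s_1,\dots].
\]
Here $s_j$, of degree $2j+2$, is the fibre integral of $e^j$ times the pullback of the Thom class of $T$.

On the fibrewise symmetric power $E^{(k)}$, the map $f$ defines a section of the bundle $\zeta\mapsto H^0(\cO_\zeta)\otimes T$ with compact zero set. Let $m_k\in H^{2k}(K)$ be the fibre integral of its localised Euler class. It vanishes if no germ in the family has multiplicity at least $k$.

To compute it, let $E$ be a line bundle with Euler class $e$ over a large projective space. For coprime positive integers $a,b$, take $T=E^a\oplus E^b$ and $f(z)=(z^a,z^b)$. Then $E^{(k)}=E\oplus\cdots\oplus E^k$, and restricting to zero sections gives
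\[
c_1=(a+b)e,\quad c_2=ab\,e^2,\quad s_j=ab\,e^{j+1},\quad m_k=\frac{e^k}{k!}\prod_{j=0}^{k-1}(a-j)(b-j).
\]
As $k\geq3$, every monomial of cohomological degree $2k$ other than $s_{k-1}$ is homogeneous of degree at least $3$ in $(a,b)$. Comparing coefficients of $ab$ yields the universal formula
\[
m_k=\frac{(k-1)!}{k}\,s_{k-1}+(\text{a polynomial in }c_1,c_2,s_0,\dots,s_{k-2}).
\]
Apply this over $V_{\alpha,\delta}\times S$, using a continuous family of holomorphic charts $(T_xS,0)\to(S,x)$. The K\"unneth components of $s_j$ are the classes $\kappa(e^jc)$. A point of multiplicity at least $k$ has $\delta$-invariant at least $\binom k2$, so $m_k=0$. Integrating over $S$ gives the relation.
\end{proof}

\end{document}
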